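\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\gk}{{\mathfrak k}}
\newcommand{\gt}{{\mathfrak t}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bM}{{\overline M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
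\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}

\title[Complete K\"ahler-Ricci solitons on spherical manifolds]
{Complete K\"ahler-Ricci solitons on homogeneous toric bundles and spherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth spherical polarized Fano fibration, compact or not, carries a complete shrinking K\"ahler-Ricci soliton exactly when it is K-polystable, and that this is decided by a barycenter of its moment polyhedron. In particular, such a soliton exists on every simply connected homogeneous toric bundle or horospherical manifold which is a Fano fibration. Nothing is assumed about the geometry at infinity.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns shrinking K\"ahler-Ricci solitons on manifolds with many symmetries. Podest\`a and Spiro \cite{PS} showed that the Fano condition is the only obstruction to the existence of a soliton on a compact homogeneous toric bundle over a flag manifold. We remove the compactness assumption, and we treat the much larger class of \emph{spherical} manifolds, those on which a Borel subgroup of a connected complex reductive group $G$ has an open orbit.

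By a \emph{shrinker} we mean a complete K\"ahler form $\omega$ with a function $f$ such that
$$\Ric(\omega)+i\partial\bar\partial f=\omega$$
and the \emph{associated vector field} $X=\frac12\nabla f$ is real holomorphic. The non-compact form of the Fano condition is the following. A smooth quasi-projective variety $M$ is a \emph{Fano fibration} if its ring of regular functions $\cO(M)$ is finitely generated, the map $M\to\Spec\cO(M)$ is projective, and $-K_M$ is ample. By a theorem of Sun and Zhang \cite{SZ}, every shrinker lives on a Fano fibration, and $X$ has positive weights on the non-constant homogeneous functions. They conjectured that a Fano fibration with such a vector field carries a shrinker if and only if it is K-polystable.

A spherical Fano fibration has a moment polyhedron $\Delta$, a distinguished interior point $\kappa\in\Delta$, a Duistermaat-Heckman polynomial $\Pi$ and a valuation cone $\cV$ (see \S2). Each $\xi$ in the vector space $\gt=\cV\cap(-\cV)$ defines a $G$-invariant vector field $X_\xi$. We call $\xi$ a \emph{Reeb element} if $X_\xi$ has the positivity property above, and in that case we put
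$$b(\xi)=\frac{\int_\Delta\lambda\, e^{-\la\lambda,\xi\ra}\,\Pi(\lambda)\,d\lambda}{\int_\Delta e^{-\la\lambda,\xi\ra}\,\Pi(\lambda)\,d\lambda}\ .$$

\begin{theo}\label{main}
Let $M$ be a smooth spherical Fano fibration and $\xi\in\gt$ a Reeb element. The following are equivalent:
\begin{itemize}
\item[i)] $M$ admits a shrinker with associated vector field $X_\xi$;
\item[ii)] $(M,\xi)$ is K-polystable;
\item[iii)] $\la\kappa-b(\xi),v\ra\geq0$ for all $v\in\cV$, with equality only for $v\in\gt$.
\end{itemize}
When they hold, the shrinker can be chosen invariant under a maximal compact subgroup of $G$.
\end{theo}

A spherical manifold is \emph{horospherical} if its generic stabilizer contains a maximal unipotent subgroup. This is the case for a homogeneous toric bundle, with any toric manifold as fiber, under the product of the group of the base and the torus of the fiber. For these manifolds stability is automatic.

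\begin{cor}\label{horo}
A smooth horospherical Fano fibration admits a shrinker if and only if its invertible regular functions are constant. In particular, a simply connected homogeneous toric bundle, with compact or non-compact fiber, admits a shrinker whenever it is a Fano fibration.
\end{cor}

Here are two explicit families. In the second one the natural action is not horospherical.

\begin{cor}\label{examples}
There is a shrinker on the total space of each of these vector bundles:
\begin{itemize}
\item[a)] $L_1^{-1}\oplus\dots\oplus L_q^{-1}$, where the $L_i$ are nef line bundles on a projective horospherical manifold $V$ and $-K_V-\sum L_i$ is ample;
\item[b)] the sum of $q$ copies of the tautological bundle of the Grassmannian of $2$-planes in $\C^N$, for $2\leq q<N$.
\end{itemize}
\end{cor}

For compact $M$, Corollary \ref{horo} contains the existence theorems of X.-J. Wang and Zhu \cite{WZ1} and of \cite{PS}. The compact case of Theorem \ref{main} is due to Delcroix \cite{De}, whose proof relies on \cite{DS}; see also \cite{Dg,LLW}. What is new here is the non-compact case.

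Non-compact shrinkers were first obtained by explicit ansatz (see \cite{FIK,DW,Ci} and the references there), and one more was found on a toric surface by blowing up a Ricci flow \cite{BCCD}. The closest work to ours is the recent paper of F. Wang and Zhu \cite{WZ2}. They construct shrinkers on toric manifolds and on embeddings of reductive groups whose polyhedron is \emph{parabolic}, that is, unbounded in only one direction, and they conjecture that this restriction is unnecessary. Theorem \ref{main} has no such restriction and applies to every spherical manifold. They also report a result of Collins, Huang, Tong and Xu which overlaps with their toric theorem. We have not seen that work, and we claim no priority in the toric case. The implication i)$\Rightarrow$ii) is not ours: it is due to Esparza and Zhang \cite{EZ} for non-compact $M$ and to Berman and Witt Nystr\"om \cite{BW} for compact $M$. It is not used in the other implications or in the corollaries.

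In \S2 we collect facts on spherical varieties and choose a compactification with an increasing sequence of K\"ahler classes. Solving a degenerate soliton equation in each class and passing to the limit is also the strategy of \cite{WZ2}. There, as in \cite{PS}, one works with a real Monge-Amp\`ere equation. We use no such reduction: in \S3 we replace it by inequalities for highest weight sections, and in \S4 we deduce that the Ding functionals are coercive, uniformly in the class. The degenerate equations are solved in \S5. In \S6 we prove the estimates that give a smooth and complete limit, and we conclude the proof of Theorem \ref{main}. The corollaries are proved in \S7.

\section{Notations and preliminaries}

Throughout, $M$ is a smooth spherical Fano fibration of dimension $n$, $B\subset G$ is a Borel subgroup and $K\subset G$ is a maximal compact subgroup. The group $\Aut_G(M)^o$ is a torus $T$. Replacing $G$ by $[G,G]\times T$, we assume that $T$ is the connected center of $G$. We write $\gt$ for the real span of its cocharacters, and $dd^c=i\partial\bar\partial$. The group acts canonically on
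$$R=\bigoplus_{r\ge0}R_r\ ,\qquad R_r=H^0(M,-rK_M)\ .$$

Let $\Lambda$ be the lattice of weights of the $B$-semi-invariant rational functions. For $m\in\Lambda$ let $h_m$ be the function of weight $m$ which equals $1$ at a fixed point of the open $B$-orbit. Put $\ga=\operatorname{Hom}(\Lambda,\R)$, and fix Euclidean norms on $\ga$ and on the space of weights. If $\ga=0$, then $M$ is a flag manifold and is K\"ahler-Einstein, so we assume $\ga\neq0$. A prime divisor $F$ on a normal model of $M$ defines $v_F\in\ga$ by $\la m,v_F\ra=\operatorname{ord}_Fh_m$. We use three standard facts, for which \cite{Ti} is a general reference.

\begin{itemize}
\item[(S1)] The vectors $v_F$, for $G$-stable divisors $F$ on equivariant models, are non-zero and generate a rational polyhedral cone $\cV$. Every rational ray of $\cV$ contains one of them. The natural map $\gt\to\ga$ identifies $\gt$ with $\cV\cap(-\cV)$, and $\cV=\ga$ if and only if $M$ is horospherical.

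\item[(S2)] (\cite{Br3,GH}) Let $\kappa$ be the sum of the roots $\alpha$ of the unipotent radical of the stabilizer of the open $B$-orbit. On every normal equivariant model there is a $B$-semi-invariant anticanonical section $s_\kappa$ of weight $\kappa$. Its divisor is $\sum n_FF$, summed over the finitely many $B$-stable prime divisors, where $n_F\geq1$, and $n_F=1$ if $F$ is $G$-stable.

\item[(S3)] (\cite{Br1,Br2,HW}) Put $\Pi(\lambda)=\prod_\alpha\la\lambda,\alpha^\vee\ra$, over the same roots. Let $L$ be an ample linearized $\Q$-line bundle on a smooth projective equivariant model, and $\phi$ a $K$-invariant metric on $L$ with curvature $\omega_\phi>0$. Let $\lambda_\phi(x)$ be the dominant point in the coadjoint orbit of the value of the moment map at $x$. Then the fibers of $\lambda_\phi$ are the $K$-orbits, its image is the moment polytope of $L$, and $(\lambda_\phi)_*\omega_\phi^n=c_0\,\Pi\,d\lambda$. The constant $c_0$ depends only on the open orbit.
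\end{itemize}

By (S2), the highest weight vectors of $R_r$, $r\ge1$, are the multiples of the sections $s_\kappa^rh_m$ with $\kappa+m/r$ in the polyhedron
$$\Delta=\{\lambda\in\kappa+\ga^*:\ \la\lambda-\kappa,v_F\ra+n_F\geq0\ \text{ for all $B$-stable } F\subset M\}\ .$$
Interior points and rational points always refer to the affine space $\kappa+\ga^*$. The point $\kappa$ is interior and vanishes on $\gt$, and $\Pi>0$ in the interior. The recession cone of $\Delta$ is generated by the highest weights of $\cO(M)$. An element $\xi\in\gt$ is Reeb when it is positive on the non-zero vectors of this cone. Then
\begin{equation}\label{reeb}
\la\lambda,\eta\ra\geq c|\lambda|-C\qquad\text{for all $\lambda\in\Delta$ and all $\eta\in\gt$ near $\xi$.}
\end{equation}
Until the end of \S6 a Reeb element $\xi$ is fixed.

\medskip
Hermitian metrics are written additively. Thus a metric $\phi$ on $-K_M$ is the same thing as a volume form $e^{-\phi}$, its curvature is $\omega_\phi=dd^c\phi$, and $s\in R_r$ gives a singular metric $\frac1r\log|s|^2$. For $\eta\in i\gk$ let $\gamma^\eta_t=\exp(-t\eta/2)$ and let $X_\eta$ be the generator of this flow. The moment map of a $K$-invariant metric is
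$$\la\mu_\phi,\eta\ra=\frac d{dt}\Big|_{t=0}(\gamma_t^\eta)^*\phi\ .$$
For $\eta\in\gt$, the function $f_\phi=\la\mu_\phi,\eta\ra=\la\lambda_\phi,\eta\ra$ satisfies $\cL_{X_\eta}\omega_\phi=dd^cf_\phi$ and $f_{\phi+y}=f_\phi+X_\eta y$. If $\omega_\phi>0$, then $X_\eta=\frac12\nabla f_\phi$. So a $K$-invariant solution of
\begin{equation}\label{soliton}
e^{-f_\phi}\omega_\phi^n=e^{-\phi}\ ,\qquad\omega_\phi>0\ ,
\end{equation}
is a shrinker with associated vector field $X_\eta$ as soon as it is complete.

\medskip
We now compactify $M$. Choose a finite dimensional $G$-module $W_0\subset\cO(M)$ which generates this algebra and on which $\xi$ has positive weights. Choose a finite dimensional $G$-module $W_1\subset R_r$ so that $M\to W_0^*\times{\mathbb P}(W_1^*)$ is a closed embedding. Take the closure in ${\mathbb P}(\C\oplus W_0^*)\times{\mathbb P}(W_1^*)$ and resolve it by equivariant blow-ups with centers outside $M$. This gives a smooth projective $\bM=M\cup D$, where $D$ is the support of the pull-back $H$ of the hyperplane at infinity.

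The pull-back of $\cO(1,1)$ minus a suitable small $\Q$-divisor supported on $D$ is ample, and it restricts to $-rK_M$ on $M$. Dividing by $r$ and adding a multiple of $H$, we find an effective $\Q$-divisor $E$ supported on $D$ such that
$$L_k=-K_{\bM}+E+kH$$
is ample for all $k\geq0$. Its moment polytope is
$$\Delta_k=\{\lambda\in\Delta:\ \la\lambda-\kappa,v_F\ra+1+\operatorname{mult}_F(E+kH)\geq0\ \text{ for all }F\subset D\}\ .$$
These polytopes increase, and each bounded subset of $\Delta$ lies in one of them. After adding a further multiple of $H$ to $E$, the points $\kappa$ and $b=b(\xi)$ are interior to $\Delta_0$.

Let $(e_i)$ be a basis of $W_0$ made of $T$-eigenvectors, orthonormal for a $K$-invariant product, and let $\psi_0$ be a smooth $K$-invariant metric on $L_0$ with positive curvature. Put
$$\rho=\log\Big(1+\sum|e_i|^2\Big)\ ,\qquad\psi_k=\psi_0+k\rho\ ,\qquad\theta_k=dd^c\psi_k\ .$$
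The function $\rho$ is proper on $M$, and $\psi_k$ belongs to the set $\cH_k$ of smooth $K$-invariant metrics on $L_k$ with positive curvature. We regard these also as metrics on $-K_M$. Then
$$e^{-\psi_k}=e^{q_k}\theta_k^n\ ,$$
where $q_k$ is the logarithm of the squared norm of the canonical section of $E+kH$, for a smooth metric. In particular $q_k$ is smooth on $M$, bounded above, and $dd^cq_k\geq-C_k\theta_k$ on $\bM$. If $M$ is compact, then $D=\emptyset$, $\rho=0$, and nothing depends on $k$.

\section{Invariant metrics and convex functions on the moment polytopes}

For $\lambda\in\Delta$, define on the open $B$-orbit
$$\sigma_\lambda=\log|s_\kappa|^2+\log|h_{\lambda-\kappa}|^2\ ,$$
where $m\mapsto\log|h_m|^2$ is extended linearly to $\ga^*$. If $\lambda$ is rational, then $\sigma_\lambda=\frac1r\log|s|^2$ for a highest weight vector $s\in R_r$. For such $\lambda$, and for a finite set $S$ of rational points, we put
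$$\Phi_\lambda=\max_{g\in K}g^*\sigma_\lambda\ ,\qquad\Phi_S=\max_{\lambda\in S}\Phi_\lambda\ .$$
These are $K$-invariant plurisubharmonic (psh) metrics. Up to a bounded function, $\Phi_\lambda$ equals $\frac1r\log\sum|s_i|^2$ for a basis $(s_i)$ of the $G$-module generated by $s$. For $\eta\in\gt$,
\begin{equation}\label{shift}
(\gamma_t^\eta)^*\Phi_\lambda=\Phi_\lambda+t\la\lambda,\eta\ra\ .
\end{equation}

\begin{lem}\label{Phi}
The following hold for rational points of $\Delta$ and for every $j\geq0$.
\begin{itemize}
\item[a)] $\Phi_\lambda\leq\psi_j+C_j$ for $\lambda\in\Delta_j$, and $\Phi_\lambda\leq\psi_0+C(1+|\lambda|)(1+\rho)$ for $\lambda\in\Delta$.
\item[b)] For each $p<\infty$ there is a finite set $S$ of interior points of $\Delta_j$ with $e^{\psi_j-\Phi_S}\in L^p(\bM)$.
\item[c)] There is $C$ such that $\Phi_{\lambda'}\leq\Phi_\lambda+C$ whenever $\lambda,\lambda'\in\Delta_0$ and $\lambda'-\lambda$ is non-negative on $\cV$.
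\item[d)] If $\min_{\lambda\in S}\la\lambda-\kappa,v\ra<0$ for all $v\in\cV\setminus\{0\}$, then $\int_Me^{-\Phi_S}<\infty$.
\end{itemize}
\end{lem}

\begin{proof}
We first show that, for a convex combination $\lambda=\sum t_i\lambda_i$,
\begin{equation}\label{affine}
\sum t_i\Phi_{\lambda_i}-C\ \leq\ \Phi_\lambda\ \leq\ \sum t_i\Phi_{\lambda_i}\ ,
\end{equation}
with $C$ depending only on the $\lambda_i$. The upper bound holds because $\sigma_\lambda$ is affine in $\lambda$. Let $s_i$ be the section that defines $\sigma_{\lambda_i}$. After trivializing the fiber at $x$, the functions $g\mapsto(g^*s_i)(x)$ lie in a finite dimensional space of real analytic functions on the connected group $K$, and this space does not depend on $x$. A product of non-zero functions of this kind is non-zero. By compactness, if each factor has sup norm $1$, the product has sup norm at least some $c>0$. Hence for every $x$ there is a single $g$ with $g^*\sigma_{\lambda_i}(x)\geq\Phi_{\lambda_i}(x)-C$ for all $i$. This gives the lower bound.

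a) The first inequality holds at the vertices of $\Delta_j$, hence on $\Delta_j$. For a suitable fixed $j$, every $\lambda\in\Delta$ is of the form $\lambda'+\sum c_im_i$, where $\lambda'\in\Delta_j$, the $m_i\in\Lambda$ generate the recession cone, and $0\leq c_i\leq C(1+|\lambda|)$. The functions $h_{m_i}$ are polynomials in the $e_i$, so $\log|h_{m_i}|^2\leq C(1+\rho)$. The second inequality follows.

b) Let $\lambda_i$ be the vertices of $\Delta_j$. A multiple of $L_j$ is globally generated, so the upper bound in \eqref{affine} gives $\max_i\Phi_{\lambda_i}\geq\psi_j-C$. Take $S=\{(1-\epsilon)\lambda_i+\epsilon\kappa\}$ with $\epsilon>0$ rational. The lower bound in \eqref{affine} gives $\psi_j-\Phi_S\leq\epsilon(\psi_j-\Phi_\kappa)+C$. The exponential of the right hand side is in $L^p$ for small $\epsilon$.

c) and d) Let $S$ be any finite set. The modules attached to its points define linear systems on $\bM$ with no base points in the open $G$-orbit. Take an equivariant log resolution $M'\to\bM$ of their base ideals, of the sum of these ideals, and of the complement of the open orbit. Let $F_l$ be the components of that complement in $M'$, with canonical sections $\tau_l$ of norm at most $1$. Let $\psi'$ be a smooth metric on $-K_{M'}$.

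By (S2), the section $s_\kappa^rh_{r(\lambda-\kappa)}$ of $-rK_{M'}$ has order $r(1+\la\lambda-\kappa,v_{F_l}\ra)$ along $F_l$. So do its translates, because $F_l$ is $G$-stable. Therefore, on the open $G$-orbit,
\begin{equation}\label{resolution}
\Phi_{S'}=\psi'+\sum_l\Big(1+\min_{\lambda\in S'}\la\lambda-\kappa,v_{F_l}\ra\Big)\log|\tau_l|^2+O(1)
\end{equation}
when $S'$ is $S$ or a single point of $S$. In the situation of d) all the coefficients for $S'=S$ are less than $1$, so $e^{-\Phi_S}$ is integrable. For c), let $S$ be the set of vertices of $\Delta_0$. By \eqref{affine}, formula \eqref{resolution} then holds for $S'=\{\lambda\}$ for all rational $\lambda\in\Delta_0$, with a uniform error. Since $v_{F_l}\in\cV$ and $\log|\tau_l|^2\leq0$, we get c) on the open orbit, and hence on $M$ by continuity.
\end{proof}

For $\phi\in\cH_k$ and $\lambda\in\Delta_k$ we define
$$u_\phi(\lambda)=\sup\,(\sigma_\lambda-\phi)\ .$$
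This is a version of the Chebyshev transform of Witt Nystr\"om \cite{WN}, and in the toric case it is the Legendre transform. It is convex, finite and lower semicontinuous on a polytope, hence continuous. Since $\phi$ is $K$-invariant,
\begin{equation}\label{young}
\phi\geq\Phi_\lambda-u_\phi(\lambda)\qquad\text{for rational }\lambda\in\Delta_k\ ,
\end{equation}
and $u_\phi(\lambda)$ is the least constant with this property.

\begin{lem}\label{legendre}
If $\lambda=\lambda_\phi(x)$ is rational, equality holds in \eqref{young} at $x$. Such points $x$ are dense in $\bM$. Moreover, for $\phi,\phi'\in\cH_k$,
\begin{equation}\label{concave}
(u_{\phi'}-u_\phi)\circ\lambda_{\phi'}\leq\phi-\phi'\ .
\end{equation}
\end{lem}

\begin{proof}
Write $\sigma_\lambda=\frac1r\log|s|^2$ and let $x'\in\bM$ be a maximum point of $\sigma_\lambda-\phi$. Differentiating along the $G$-orbit of $x'$, we see that the functional $\eta\mapsto(\eta\cdot s)(x')/s(x')$ on the Lie algebra of $G$ is the complex linear extension of $r\mu_\phi(x')$. It equals $r\lambda$ on the Cartan subalgebra and vanishes on the positive root spaces. Being real on $i\gk$, it also vanishes on the negative ones. Thus $\mu_\phi(x')=\lambda$, and $x\in Kx'$ by (S3). This proves the first claim.

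Density holds because $\lambda_\phi$ induces a homeomorphism $\bM/K\to\Delta_k$. The first claim for $\phi'$ and \eqref{young} for $\phi$ give \eqref{concave} on a dense set, and both sides are continuous.
\end{proof}

\section{The uniform coercivity of the Ding functionals}

From now until the end of the existence proof we assume condition iii) of Theorem \ref{main}. Applied to $\pm v$ with $v\in\gt$, it says that $\xi$ is a critical point of the strictly convex function
\begin{equation}\label{W}
W(\eta)=\int_\Delta e^{-\la\lambda,\eta\ra}\,\Pi\,d\lambda\ ,\qquad\eta\in\gt\ .
\end{equation}
By \eqref{reeb}, the corresponding integrals $W_k$ over $\Delta_k$ converge to $W$ uniformly near $\xi$. So for large $k$ the function $W_k$ has a critical point $\xi_k$, and $\xi_k\to\xi$. Put
$$d\nu_k=W_k(\xi_k)^{-1}e^{-\la\lambda,\xi_k\ra}\,\Pi\,d\lambda\ \text{ on }\Delta_k\ ,\qquad V_k=c_0W_k(\xi_k)\ .$$
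The numbers $V_k$ have a positive limit. The barycenters $b_k$ of the probability measures $\nu_k$ vanish on $\gt$ and tend to $b$. When $k$ is given, the symbols $X$, $\gamma_t$ and $f_\phi$ refer to $\xi_k$. By (S3),
\begin{equation}\label{DH}
(\lambda_\phi)_*\big(e^{-f_\phi}\omega_\phi^n\big)=V_k\,\nu_k\ ,\qquad 1-\beta\leq f_\phi\leq C_k\qquad(\phi\in\cH_k)\ ,
\end{equation}
for a constant $\beta\geq1$ independent of $k$.

We define the Ding functional on $\cH_k$ by
$$\cD_k(\phi)=\int_{\Delta_k}u_\phi\,d\nu_k-\log\int_Me^{-\phi}\ .$$
It does not change when a constant is added to $\phi$. By \eqref{shift}, and because $b_k$ vanishes on $\gt$, it does not change when $\phi$ is pulled back by $\gamma_1^\eta$ with $\eta\in\gt$. By these two operations we can make $\phi$ \emph{normalized}. This means that $u_\phi(b_k)=0$ and that $u_\phi$ has at $b_k$ a subgradient $a\in\ga$ orthogonal to $\gt$. We then write
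$$\tilde u(\lambda)=u_\phi(\lambda)-\la\lambda-b_k,a\ra\geq0\ ,\qquad I=\int\tilde u\,d\nu_k=\int u_\phi\,d\nu_k\ .$$
This kind of normalization is familiar for toric varieties and group compactifications \cite{BB,LTZ}.

\begin{prop}\label{coercive}
There are $k_0\ge1$ and $c,C>0$ such that, for all $k\geq k_0$ and all normalized $\phi\in\cH_k$,
$$\cD_k(\phi)\geq\tfrac12I+c|a|-C\ .$$
Moreover $\inf_{\cH_k}\cD_k\leq C$.
\end{prop}

\begin{proof}
All constants in this proof are independent of $k$ and $\phi$. The value of a convex function at the center of a ball is at most its mean on the ball. The densities of the $\nu_k$, $k\geq j$, are uniformly positive on compact subsets of the interior of $\Delta_j$. Hence
\begin{equation}\label{mean}
\tilde u\leq C_\Omega I\quad\text{on each compact subset $\Omega$ of the interior of $\Delta_j$, for $k\geq j$.}
\end{equation}
Fix $\delta>0$ so that the closed ball of radius $2\delta$ about $b$ is interior to $\Delta_0$, and let $|b_k-b|\leq\delta$. By convexity and $\tilde u(b_k)=0$,
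\begin{equation}\label{cone}
\tilde u(\lambda)\leq C_1I\,|\lambda-b_k|\qquad\text{for }|\lambda-b_k|\leq\delta\ .
\end{equation}

Let $m$ be in the dual cone $\cV^\vee$, with $|m|\leq\delta$. By Lemma \ref{Phi} c) and the continuity of $u_\phi$,
$$\la m,a\ra\leq u_\phi(b_k+m)\leq u_\phi(b_k)+C=C\ .$$
Identify $\ga$ with $\ga^*$ and project $a$ to the cone $-\cV$. This gives $a=-v+m'$ with $v\in\cV$, $m'\in\cV^\vee$ and $v\perp m'$. The last inequality shows that $|m'|\leq C/\delta$. Both $a$ and $m'$ are orthogonal to $\gt$, hence so is $v$. By iii), there is $c_1>0$ with $\la\kappa-b,\cdot\ra\geq c_1|\cdot|$ on $\cV\cap\gt^\perp$. Therefore
\begin{equation}\label{slope}
\la\kappa-b,a\ra\leq-c_1|a|+C\ .
\end{equation}

For small $\epsilon>0$ put $b'=b+\epsilon(\kappa-b)$. Let $S$ be a finite set of rational points within distance $\epsilon^2$ of $b'$, whose convex hull has $b'$ in its interior. For $v\in\cV\setminus\{0\}$,
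$$\min_{\lambda\in S}\la\lambda-\kappa,v\ra<\la b'-\kappa,v\ra=(1-\epsilon)\la b-\kappa,v\ra\leq0\ .$$
So Lemma \ref{Phi} d) and \eqref{young} give
\begin{equation}\label{mass}
\log\int_Me^{-\phi}\leq\max_Su_\phi+C\ .
\end{equation}
Choose $k_0$ so that $|b_k-b|\leq\epsilon^2$ for $k\geq k_0$. For $\lambda\in S$, the vector $\lambda-b_k$ is within $2\epsilon^2$ of $\epsilon(\kappa-b)$. By \eqref{cone} and \eqref{slope},
$$u_\phi(\lambda)\leq C_1\big(\epsilon|\kappa-b|+2\epsilon^2\big)I-(c_1\epsilon-2\epsilon^2)|a|+C\ .$$
Since $C_1$ and $c_1$ do not depend on $\epsilon$, we can fix $\epsilon$ so that the right hand side is at most $\frac12I-c|a|+C$. With \eqref{mass}, this proves the first claim.

For the second, let $\phi^*$ be the upper semicontinuous regularization of the supremum of $\Phi_\lambda-|\lambda|^2$ over rational $\lambda\in\Delta_k$. It is a $K$-invariant psh metric on $L_k$, and $\phi^*\leq\psi_0+C(1+\rho)^2$ by Lemma \ref{Phi} a). By regularization \cite{BK} and averaging over $K$, it is the decreasing limit of metrics $\phi^i\in\cH_k$. These satisfy $u_{\phi^i}\leq|\lambda|^2$, so
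$$\limsup_i\cD_k(\phi^i)\leq\int|\lambda|^2d\nu_k-\log\int_Me^{-\psi_0-C(1+\rho)^2}\ .$$
The right hand side is bounded above independently of $k$, by \eqref{reeb}.
\end{proof}

For $k\geq k_0$, let $\cN_k$ be the set of normalized $\phi\in\cH_k$ with $\cD_k(\phi)\leq\inf\cD_k+1$.

\begin{cor}\label{bounds}
Every $\phi\in\cN_k$ satisfies $\phi\leq\psi_k+C_k$. It also satisfies the following bounds, whose data depend neither on $\phi$ nor on $k$.
\begin{itemize}
\item[a)] For $j\leq k$ and $p<\infty$, one has $e^{\psi_j-\phi}\leq\Theta_{j,p}$ for some $\Theta_{j,p}\in L^p(\bM)$.
\item[b)] $C^{-1}\leq\int_Me^{-\phi}\leq C$.
\item[c)] For every $\rho_0$ there are $\tau,C>0$ such that $\gamma_{-\tau}^*\phi\leq\psi_0+C$ on $\{\rho<\rho_0\}$.
\end{itemize}
\end{cor}

\begin{proof}
Proposition \ref{coercive} gives $I+|a|\leq C$ and $|\cD_k(\phi)|\le C$, hence b). By \eqref{mean}, $u_\phi$ is bounded above on the finite set of Lemma \ref{Phi} b), and \eqref{young} gives a). Next,
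$$u_\phi(\lambda)\geq\la\lambda-b_k,a\ra\geq-C(1+|\lambda|)\ .$$
By Lemma \ref{legendre} and \eqref{shift}, for $x$ in a dense set there is a rational $\lambda\in\Delta_k$ with
$$\gamma^*_{-\tau}\phi(x)=\Phi_\lambda(x)-\tau\la\lambda,\xi_k\ra-u_\phi(\lambda)\ .$$
For $\tau=0$, Lemma \ref{Phi} a) gives $\phi\leq\psi_k+C_k$. If $\rho(x)<\rho_0$, the same lemma and \eqref{reeb} bound the right hand side by
$$\psi_0(x)+C(1+|\lambda|)(1+\rho_0)-\tau(c|\lambda|-C)\ .$$
For $\tau$ large this gives c).
\end{proof}

\section{The solitonic equation on the compactification}

We use two results on the complex Monge-Amp\`ere equation. The first is Ko\l odziej's estimate \cite{Ko}: on a compact K\"ahler manifold $(\bM,\theta)$, the oscillation of a K\"ahler potential $z$ is bounded in terms of the $L^2$ norm of $(\theta+dd^cz)^n/\theta^n$. The second is a theorem of Y. Wang \cite{Wa}: a continuous psh function with bounded Laplacian, whose Monge-Amp\`ere density is positive and H\"older continuous, is of class $C^{2,\alpha}$ for some $\alpha>0$, with interior estimates.

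The next two lemmas are variants of known ones. The equation in the second was introduced by Zhu \cite{Zh}, and the device for handling $y$ is P\u aun's \cite{Pau}; see also \cite{BBEGZ} and \cite[\S2]{WZ2}. For a K\"ahler form $\omega$ we write
$$\Box y=\tr_\omega dd^cy-Xy\ .$$

\begin{lem}\label{AY}
Let $\theta$ be a K\"ahler form on $\bM$. On an open set, let $\omega$ be a K\"ahler form with $e^{-f}\omega^n=e^U\theta^n$ and $dd^cf=\cL_X\omega$. Put $A=\tr_\theta\omega$ and $A'=\tr_\omega\theta$. Then
$$\Box\log A\geq\frac{\tr_\theta dd^cU}{A}-C(1+A')\ ,\qquad A\leq n\,e^{f+U}(A')^{n-1}\ ,$$
where $C$ depends only on $\theta$ and on the $C^1$ norm of $X$.
\end{lem}

\begin{proof}
The Aubin-Yau inequality reads
$$\tr_\omega dd^c\log A\geq-A^{-1}\tr_\theta\Ric(\omega)-CA'\ .$$
Here $\Ric(\omega)=\Ric(\theta)-dd^cU-\cL_X\omega$, and
$$\tr_\theta\cL_X\omega=XA+\la\cL_X\theta,\omega\ra_\theta\geq XA-CA\ .$$
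Since $A^{-1}\leq A'$, the first inequality follows. The second is an elementary inequality for the eigenvalues of $\omega$ with respect to $\theta$.
\end{proof}

In the rest of this section $k\geq k_0$ is fixed, $\psi=\psi_k$ and $\theta=\theta_k$.

\begin{lem}\label{CY}
Let $\psi+y\in\cH_k$ and let $q$ be a smooth $K$-invariant function on $\bM$. Suppose that
$$q\leq C_0\ ,\qquad dd^cq\geq-C_0\theta\ ,\qquad\|e^{-y}\|_{L^2}\leq C_0\ ,\qquad\int e^{q-y}\theta^n=V_k\ .$$
Then there is $\phi=\psi+z\in\cH_k$ with $e^{-f_\phi}\omega_\phi^n=e^{q-y}\theta^n$ and
$$|z|\leq C\ ,\qquad\tr_\theta\omega_\phi\leq Ce^{-y}\ ,$$
where $C$ depends only on $k$ and $C_0$.
\end{lem}

\begin{proof}
We first estimate a solution with $\sup z=0$. By \eqref{DH}, the functions $f_\phi$, $Xz$ and $Xy$ are bounded. So $|z|\leq C$ by Ko\l odziej's estimate. Since $\theta+dd^cy>0$, we have
$$A^{-1}\tr_\theta(\theta+dd^cy)\leq\tr_{\omega_\phi}(\theta+dd^cy)\leq A'+\Box y+C\ .$$
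Lemma \ref{AY} then gives $\Box(\log A+y)\geq-C(1+A')$, while $\Box z\leq C-A'$. For a large constant $N$, it follows that $A'\leq C$ at a maximum point of $\log A+y-Nz$. Hence $A\leq Ce^{-y}$ at that point, and therefore everywhere.

For existence, consider $e^{-tf_\phi}\omega_\phi^n=e^{q-y+c_t}\theta^n$ for $t\in[0,1]$, in the unknowns $\phi\in\cH_k$ and $c_t\in\R$. Integration shows that $c_t$ is bounded and $c_1=0$. Yau's theorem gives a solution for $t=0$. The linearization is $(\dot z,\dot c)\mapsto\Box\dot z-\dot c$, with $tX$ in place of $X$. It is onto, by the maximum principle and because $\Box$ has index zero. The estimates above hold uniformly in $t$ and bound $z$ in $C^{1,\alpha}$. So the Monge-Amp\`ere density is bounded in $C^\alpha$, and \cite{Wa} and the Schauder estimates bound all higher derivatives. The set of solvable $t$ is thus open and closed.
\end{proof}

\begin{prop}\label{approx}
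There is a smooth $K$-invariant solution $\phi_k$ of \eqref{soliton} on $M$, for the element $\xi_k$, such that $\phi_k-\psi_k\in C^1(\bM)$ and
$$\omega_{\phi_k}\leq C_k\theta_k\ ,\qquad1-\beta\leq f_{\phi_k}\leq C_k\ .$$
It satisfies a) and c) of Corollary \ref{bounds}, with data independent of $k$.
\end{prop}

\begin{proof}
We apply one step of the Ricci iteration (cf. \cite{Ru,BBEGZ}) to a minimizing sequence $\psi+y_i\in\cN_k$ of $\cD_k$. By Corollary \ref{bounds}, $y_i\leq C_k$ and $e^{-y_i}\leq\Theta_{k,p}$ for all $p$. After passing to a subsequence, $y_i$ converges almost everywhere to a $\theta$-psh function $y$. These bounds justify the limits of integrals below.

Choose smooth $K$-invariant functions $q^i$ decreasing to $q_k$, with $dd^cq^i\geq-C\theta$. Let $\mu_i$ and $\mu$ be the probability measures proportional to $e^{q^i-y_i}\theta^n$ and $e^{q_k-y}\theta^n$. The normalizing factors converge to a positive limit. So Lemma \ref{CY} gives $\phi^i=\psi+z_i\in\cH_k$ with
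$$e^{-f_{\phi^i}}\omega_{\phi^i}^n=V_k\,\mu_i\ ,\qquad|z_i|\leq C\ ,\qquad\tr_\theta\omega_{\phi^i}\leq Ce^{-y_i}\ .$$
The $z_i$ are bounded in every $W^{2,p}$, so a subsequence converges in $C^{1,\alpha}$ to some $z$. Integrating \eqref{concave} with the help of \eqref{DH}, we get
$$\inf\cD_k\leq\cD_k(\phi^i)\leq\cD_k(\psi+y_i)+\int(y_i-z_i)\,d\mu_i-\log\frac{\int e^{q_k-z_i}\theta^n}{\int e^{q_k-y_i}\theta^n}\ .$$
In the limit,
$$\log\int e^{y-z}d\mu\leq\int(y-z)\,d\mu\ .$$
This is the equality case of Jensen's inequality, so $y-z$ is constant.

Thus $y\in C^{1,\alpha}(\bM)$, and $\phi=\psi+y$ satisfies $\tr_\theta\omega_\phi\leq Ce^{-y}\leq C_k$. The functions $f_{\phi^i}$ converge uniformly to $f_\phi$, and the Monge-Amp\`ere operator is continuous under uniform convergence. Hence
$$e^{-f_\phi}\omega_\phi^n=V_k\,e^{-\phi}\Big/\int_Me^{-\phi}\ .$$
On $M$ the density of $\omega_\phi^n$ is positive and locally H\"older continuous. So $\phi$ is smooth there, by \cite{Wa} and the Schauder estimates, and $\omega_\phi>0$. The bounds of Corollary \ref{bounds} pass from $\psi+y_i$ to $\phi$. By b), the constant that must be added to $\phi$ to obtain \eqref{soliton} is bounded independently of $k$.
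\end{proof}

\section{The passage to the limit and the proof of Theorem \ref{main}}

If $M$ is compact, Proposition \ref{approx} already gives a shrinker. In the next three lemmas $M$ is non-compact, and we write $\omega_k$ and $f_k$ for $\omega_{\phi_k}$ and $f_{\phi_k}$. Constants depend on $k$ only when this is indicated.

\begin{lem}\label{lower}
For every $j\geq0$ there is $C_j$ such that $\phi_k\geq\psi_j-C_j$ for all $k>j$, $k\ge k_0$.
\end{lem}

\begin{proof}
We adapt B\l ocki's use of the Alexandrov maximum principle \cite{Bl}. The point is that $f_k$, which is not uniformly bounded, is bounded on the contact set.

The function $y=\phi_k-\psi_j$ tends to $+\infty$ along $D$, so it attains its minimum $y_0$ at a point of $M$. Take a coordinate ball $\{|\zeta|\leq1\}$ of $\bM$ centered there. By compactness of $\bM$, we can arrange that $\epsilon\,dd^c|\zeta|^2\leq\theta_j\leq C\,dd^c|\zeta|^2$ on it, with $\epsilon>0$ and $C$ depending only on $j$. Put $\tilde y=y+\epsilon|\zeta|^2$.

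For each real linear form $l$ of norm less than $\epsilon$, the function $\tilde y-l$ attains its minimum over the ball at an interior point that lies in $M$. Let $\Gamma$ be the set of all these points. The image of $\Gamma$ under $\nabla\tilde y$ is the ball of radius $\epsilon$. On $\Gamma$ we have
$$D^2\tilde y\geq0\ ,\qquad|\nabla y|\leq3\epsilon\ ,\qquad y\leq y_0+\epsilon\ .$$
In particular $f_k=f_{\psi_j}+Xy\leq C_j$ on $\Gamma$. Also $0\leq dd^c\tilde y\leq\omega_k$ there, and $\omega_k^n=e^{f_k+q_j-y}\theta_j^n$. For a non-negative real Hessian one has $\det D^2\tilde y\leq C_n(\det\tilde y_{a\bar b})^2$. So the area formula and Corollary \ref{bounds} a) give
$$\epsilon^{2n}\leq C\int_\Gamma\det D^2\tilde y\leq C_j\int_\Gamma e^{-2y}\leq C_j\,e^{y_0+\epsilon}\int_{\bM}\Theta_{j,3}^3\ .$$
This bounds $y_0$ from below.
\end{proof}

Put $y_k=\phi_k-\psi_0$. This function tends to $+\infty$ along $D$, it is bounded below uniformly in $k$, and
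\begin{equation}\label{barrier}
\Box y_k=n-\tr_{\omega_k}\theta_0-f_k+f_{\psi_0}\leq C-\tr_{\omega_k}\theta_0-(f_k+\beta)\ .
\end{equation}
The next estimate replaces the non-negativity of the scalar curvature of a shrinker, which is not available for the incomplete metrics $\omega_k$. It is close in spirit to Klartag's Hessian bound for moment measures \cite{Kl}.

\begin{lem}\label{gradient}
One has $Xf_k=|\partial f_k|^2_{\omega_k}\leq\beta(f_k+\beta)$ on $M$.
\end{lem}

\begin{proof}
Let $Z$ be the holomorphic $(1,0)$-field with real part $X$. Put
$$w=|Z|^2=|\partial f_k|^2=Xf_k\ ,\qquad\ell=f_k+\beta\geq1\ .$$
The Lie derivative of \eqref{soliton} along $X$ gives $\Box f_k=-f_k$. The Bochner formula, with $\Ric(\omega_k)=\omega_k-\cL_X\omega_k$ and $[X,Z]=0$, gives $\Box w=|\nabla Z|^2-w$. Since $|\partial w|^2\leq w|\nabla Z|^2$, we have $\Box\log w\geq-1$ where $w>0$. On the other hand $\Box\log\ell=-1+\beta/\ell-w/\ell^2$. Hence
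$$\Box\log\frac w\ell\geq\frac1\ell\Big(\frac w\ell-\beta\Big)\ .$$
By Proposition \ref{approx}, $w$ and $\ell$ are bounded by a constant $C_k$. So for $\epsilon>0$ the function $\log(w/\ell)-\epsilon y_k$ attains its maximum in $M$. At that point \eqref{barrier} gives $w/\ell\leq\beta+\epsilon C\ell\leq\beta+\epsilon C_k$. Therefore
$$w/\ell\leq(\beta+\epsilon C_k)\,e^{\epsilon(y_k-\min y_k)}\qquad\text{on }M\ .$$
Now let $\epsilon\to0$ with $k$ fixed.
\end{proof}

\begin{lem}\label{local}
On each compact subset of $M$, the functions $y_k$ and $\tr_{\theta_0}\omega_k$ are bounded independently of $k$.
\end{lem}

\begin{proof}
Fix $\rho_0$, take $\tau$ from Corollary \ref{bounds} c), and let $\rho(x)<\rho_0$. The function $\chi(t)=(\gamma_t^*\phi_k-\psi_0)(x)$ has $\chi'(t)=f_k(\gamma_tx)$. So, by Lemma \ref{gradient},
$$0\leq\chi''\leq\beta(\chi'+\beta)\ .$$
We know that $\chi(-\tau)\leq C$. By Lemma \ref{lower} and the boundedness of $f_{\psi_0}$, we also have $\chi(-\tau-1)\geq-C$. Convexity gives $\chi'(-\tau-1)\leq C$. The differential inequality then bounds $\chi'$ on $[-\tau-1,0]$. Hence $y_k(x)=\chi(0)\leq C$.

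Next apply Lemma \ref{AY} on $M$, with $\theta=\theta_0$ and $U=q_0-y_k$. Since $\tr_{\theta_0}dd^cU\geq-C-A$, we get $\Box\log A\geq-C(1+A')$. By \eqref{barrier}, for a large constant $N$,
$$\Box(\log A-Ny_k)\geq A'+(f_k+\beta)-C\ .$$
As $A\leq C_k$, the function $\log A-Ny_k$ attains its maximum in $M$. At that point both $A'$ and $f_k$ are bounded. So there $A\leq Ce^{-y_k}$, and
$$\log A-Ny_k\leq C-(N+1)y_k\leq C\ .$$
Thus $A\leq Ce^{Ny_k}$ on all of $M$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
iii)$\Rightarrow$i). By Lemma \ref{local}, the $y_k$ are locally bounded in $C^{1,\alpha}$. So the functions $\log(\omega_k^n/\theta_0^n)=f_k+q_0-y_k$ are locally bounded in $C^\alpha$. By \cite{Wa} and the Schauder estimates, a subsequence of $\phi_k$ converges smoothly on compact sets. The limit $\phi$ is a $K$-invariant solution of \eqref{soliton} for the element $\xi$. Writing $f=f_\phi$ and $y=\phi-\psi_0$, we have
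\begin{equation}\label{limit}
|\partial f|^2\leq\beta(f+\beta)\ ,\qquad f+\beta\geq1\ ,\qquad y\geq j\rho-C_j\quad\text{for every }j\ .
\end{equation}

We claim that $f$ is proper. Let $c>0$ be the least weight of $\xi$ on $W_0$. Given $x\in M$, put $t=\rho(x)/c$ and $x'=\gamma^\xi_{-t}x$. Then $x'$ lies in the compact set $\{\sum|e_i|^2\leq1\}$. Along the flow $f$ is non-decreasing, and $X_\xi y=f-f_{\psi_0}\leq f+C$. Hence
$$j\rho(x)-C_j\leq y(x)\leq C+\frac{\rho(x)}c\,\big(f(x)+C\big)\ .$$
So $\liminf_{\rho\to\infty}f\geq cj-C$ for every $j$, which proves the claim. By \eqref{limit}, the proper function $\sqrt{f+\beta}$ has bounded gradient. Therefore $\omega_\phi$ is complete.

\medskip
i)$\Rightarrow$ii). This is \cite{BW} if $M$ is compact. Otherwise it is \cite[Thm. 1.3]{EZ}, which states that the polarized Fano fibration associated with a non-compact shrinker is K-polystable. That fibration is the given one, because in both the ring $R$ is spanned by the holomorphic pluri-anticanonical sections that are homogeneous for $\xi$.

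\medskip
ii)$\Rightarrow$iii). We recall the definition from \cite[\S5]{SZ}. A special test configuration is a $\C^*$-equivariant degeneration of $(M\to\Spec\cO(M),\xi)$ over $\C$ to a polarized Fano fibration $M_0$ with klt singularities. It induces a decreasing filtration of $R$, and the generator $\eta$ of the $\C^*$-action on $M_0$ has weight $e$ on the $e$-th graded piece. Up to a positive factor, the weighted volume of $M_0$ is $\lim r^{-n}\sum e^{-\la w,\cdot\ra/r}$, summed over the weights $w$ of $H^0(M_0,-rK_{M_0})$. Its derivative at $\xi$ in the direction $\eta$ is the Futaki invariant. K-polystability means that this invariant is always non-negative, and vanishes only for product configurations.

We use the degenerations that Delcroix \cite{De} used in the compact case. Since $\cV$ and its faces are rational, it suffices to check iii) for $v\in\cV\setminus\{0\}$ integral on $\Lambda$. Write $v=c\,v_F$ with $F$ a $G$-stable divisor, and filter $R$ by
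$$R_r^{\geq e}=\{s\in R_r:\ c\,(\operatorname{ord}_Fs-r)\geq e\}\ .$$
Here $\operatorname{ord}_F$ is the order as a pluri-anticanonical section on a model containing $F$. This filtration is multiplicative and $G$-stable. By (S2), $R_r^{\geq e}$ is the sum of the simple submodules of highest weight $r\kappa+m$ with $\la m,v\ra\geq e$.

Let $\cR=\bigoplus_et^{-e}R^{\geq e}$ be the Rees algebra and $B_u$ the unipotent radical of $B$. Then $\cR^{B_u}\simeq R^{B_u}[t]$ and $(\gr R)^{B_u}\simeq R^{B_u}$, and $R^{B_u}$ is the algebra of the lattice points of a rational polyhedral cone. A rational $G$-algebra is a finitely generated normal domain if its $B_u$-invariants are (\cite[App. D]{Ti}). So $\cX=\Proj\cR$ is normal and flat over $\C$. Its central fiber $M_0=\Proj\gr R$ is a normal spherical variety, projective over $\Spec\gr R_0$.

The variety $\cX$ is spherical for $G\times\C^*$. By (S2), the section $s_\kappa\wedge t\partial_t$ vanishes to order one along $M_0$. Thus $s_\kappa$ has order zero along $M_0$ as a section of $-K_{\cX/\C}$, as it does as an element of $\cR$. It follows that $\cO(r)=-rK_{\cX/\C}$ equivariantly, for divisible $r$. In particular $-K_{M_0}$ is $\Q$-Cartier and ample. A $\Q$-Gorenstein spherical variety is klt \cite{Pas}, so $\cX$ is a special test configuration.

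By Weyl's dimension formula, the weighted volume of $M_0$ at $\xi+s\eta$ is a positive constant times
$$\int_\Delta e^{-\la\lambda,\xi\ra-s\la\lambda-\kappa,v\ra}\,\Pi\,d\lambda\ .$$
So the Futaki invariant is a positive multiple of $\la\kappa-b,v\ra$, and this number is non-negative.

If it vanishes, $\cX$ is a product. The filtration is then defined by a one-parameter subgroup $\eta'$ of the group of graded automorphisms of $R$ that commute with $\xi$. This is a linear algebraic group, because $R$ is finitely generated and the eigenspaces of $\xi$ in each $R_r$ have finite dimension. The stabilizer of the filtration is the semidirect product of the centralizer of $\eta'$ and a normal unipotent subgroup. It contains the image of $G$, which is reductive. After conjugating $\eta'$ inside this stabilizer, we may therefore assume that $\eta'$ commutes with $G$. Then $\eta'$ lies in $T$, and $v\in\gt$.
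\end{proof}

\section{Homogeneous toric bundles and other examples}

\begin{proof}[Proof of Corollary \ref{horo}]
A non-constant invertible function $h$ has a zero or a pole on a smooth compactification, so $dh/h$ has a non-zero period and $\pi_1(M)$ is infinite. A shrinker has finite fundamental group \cite{Wy}. This proves necessity, and it shows that the condition holds when $M$ is simply connected.

Suppose now that the invertible functions are constant. The recession cone of $\Delta$ then contains no line. Since $\gt=\cV=\ga$, the Reeb elements form a non-empty open convex cone. Consider on it the function
$$W(\eta)=\int_\Delta e^{-\la\lambda-\kappa,\eta\ra}\,\Pi\,d\lambda$$
of \eqref{W}. It tends to $+\infty$ as $|\eta|\to\infty$, because $\kappa$ is interior to $\Delta$. A boundary point of the cone vanishes on some recession direction, along which $\Pi$ is non-decreasing, so the integral diverges there. By Fatou's lemma, $W$ tends to $+\infty$ at the boundary too. Hence $W$ has a minimum point $\xi$. There $b(\xi)=\kappa$, and iii) holds.
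\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
a) The total space $M$ is horospherical under a finite cover of $G\times(\C^*)^q$, and its invertible functions are constant. Nef line bundles on $V$ are globally generated \cite{Ti}, so $M$ has a projective morphism to $\bigoplus H^0(V,L_i)^*$. The bundle $-K_M$ is the pull-back of $-K_V-\sum L_i$ by an affine map, hence ample. So Corollary \ref{horo} applies.

b) Put $d=N-q\geq1$. The total space $M$ is projective over $\operatorname{Hom}(\C^q,\C^N)$, and $-K_M$ is the pull-back of $\cO(d)$. So $M$ is a Fano fibration. The Cauchy formula and the Borel-Weil theorem give, in terms of Schur functors,
$$R_r=\bigoplus_{m_1\geq m_2\geq0}{\mathbb S}^{(m_1,m_2)}\C^q\otimes{\mathbb S}^{(m_1+rd,\,m_2+rd)}(\C^N)^*\ .$$
These modules are multiplicity free, so $M$ is spherical under $SL_N\times SL_q\times\C^*$. In the coordinates $(m_1,m_2)$ we have $\Delta=\{m_1\geq m_2\geq0\}$, and up to a constant
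$$\Pi=(m_1-m_2)^2\,(m_1m_2)^{q-2}\,\big((m_1+d)(m_2+d)\big)^{N-2}\ .$$
The central weight is $m_1+m_2-2q$, and $\kappa$ takes the value $2$ on the first simple coroot of $SL_q$. Hence $\kappa=(q+1,q-1)$. The highest weights in a product of two of the modules above are obtained from the sum of their highest weights by subtracting non-negative multiples of $(1,-1)$. The $2\times2$ minors show that non-zero multiples occur. Thus $\cV=\{v_1\leq v_2\}$ and $\gt=\R(1,1)$.

Put $s=(m_1+m_2)/2$ and $x=(m_1-m_2)/2$. Let $\xi$ minimize $W$ among Reeb elements, as in the previous proof, and let ${\mathbb E}$ denote the mean for $e^{-\la\lambda,\xi\ra}\Pi\,d\lambda$. Then ${\mathbb E}s=q$, and condition iii) becomes ${\mathbb E}x>1$.

For fixed $s$, the density of $x\in[0,s]$ is proportional to
$$x^2(s^2-x^2)^{q-2}\big((s+d)^2-x^2\big)^{q+d-2}\ .$$
Put $e=2q-4+s/4$. The ratio of this density to $x^2(s^2-x^2)^e$ is non-decreasing in $x$, because
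$$(q+d-2)\frac{s^2-x^2}{(s+d)^2-x^2}\leq(q+d-2)\frac{s^2}{(s+d)^2}\leq q-2+\frac s4\ .$$
So the conditional mean of $x$ is at least
$$s\,\frac{\Gamma(2)\,\Gamma(e+\frac52)}{\Gamma(\frac32)\,\Gamma(e+3)}\ \geq\ \frac{2s}{\sqrt{\pi\,(2q-\frac32+\frac s4)}}\ .$$
The law of $s$ is log-concave on $[0,\infty)$ by Pr\'ekopa's theorem, so ${\mathbb E}s^2\leq2({\mathbb E}s)^2=2q^2$. Jensen's inequality, for this law weighted by $s/q$, now gives
$${\mathbb E}x\geq\frac{2q}{\sqrt{\pi(5q-3)/2}}>1\ .$$
Thus iii) holds, and Theorem \ref{main} applies.
\end{proof}

\end{document}
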